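\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the large clusters of Brownian loops in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

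\begin{document}

\begin{abstract}
We study the critical Brownian loop-soup on the cable graph of a box of size $N$ in $\Z^d$, for all $d>6$. The volume of the largest cluster is asymptotic to a constant times $N^4\log N$, with Gumbel fluctuations of order $N^4$. The macroscopic clusters obey a law of large numbers at the scale $N^{d-6}$, and they converge to super-Brownian excursions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

At one special intensity, the clusters of the Brownian loop-soup on the cable graph of $\Z^d$ are the sign clusters of the Gaussian Free Field (GFF), and their two-point function is explicit \cite{Lupu}. Werner \cite{W} combined this with the ideas of Aizenman \cite{Aiz} to prove two results for $d>6$. In a box of size $N$, with high probability, no cluster has more than $c_0N^4\log N$ points, and more than $N^{d-6}/\log^2N$ clusters have diameter greater than $N/2$. He also predicted that large clusters are described by integrated super-Brownian excursions.

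Much has been proved since. Cai and Ding \cite{CD} found the one-arm probability and the tail of the volume up to constants for $d>6$ (see \cite{RSZ,Gao} for other proofs of the one-arm bound). Drewitz, Pr\'evost and Rodriguez \cite{DPRvol} showed that the largest cluster in a box has volume at least of order $N^4$, and that there are at least $cN^{d-6}/\log N$ clusters of such a volume. Scaling limits for $d=3,4,5$ are obtained in \cite{CDscale,DPRfrac}, and the logarithmic corrections for $d=6$ in \cite{Gao}. For high-dimensional Bernoulli percolation, the super-Brownian limit has recently been established (see \cite{BRH,CCFK} and the references therein). For loop-soups with $d>6$, to our knowledge, the logarithmic gaps and the scaling limit have remained open.

We settle these questions for all $d>6$:

- The largest cluster has $(a_d+o(1))N^4\log N$ points, where $a_d$ is expressed in terms of the largest $\mu$ for which $-\Delta V=\mu+V^2$ can be solved in the cube. At the finer scale $N^4$, the largest volumes form a Poisson process.

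- The clusters, viewed as measures and as compact sets, converge to super-Brownian excursions, and their empirical distribution satisfies a law of large numbers. In particular, the number of macroscopic clusters is of order exactly $N^{d-6}$.

Here is the idea. Let $\cC$ be the cluster of $x$, say with positive sign, and let $u$ be a small slowly varying function. Shifting the GFF $\phi$ by $u$ multiplies the law of $\cC$ by
$$\exp\Big(\sum_{y\in\cC}(-\Delta u)(y)\phi_y-\tfrac12Q\Big),$$
where $Q$ is essentially the integral of $u^2$ against the equilibrium measure of $\cC$. We prove that for $d>6$, both this measure and $\phi 1_\cC$ are close to multiples of the counting measure on $\cC$, outside an event of stretched-exponentially small probability. The exponent is then the sum over $\cC$ of an expression of the form $-\Delta u-{\rm const}\cdot u^2$, and this gives the equation of super-Brownian motion. The errors are small enough to allow for complex $u$ and to reach the large deviations that govern the maximum.

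The exploration martingale that we use goes back to \cite{LW,DW}, and the relation between shifts and cluster capacity to \cite{DPRcap,DPRexp}. The description of the cluster seen from one of its points by means of an additional Brownian path is that of \cite{Wswitch}. The weighted escape probability that defines our constant $\gamma$ appears in \cite{Gao} for $d=6$.

Section \ref{Sback} contains the background and the statements. Section \ref{Scont} deals with the continuum, and Sections \ref{Sexp} and \ref{Slap} contain the main estimates. The two theorems are proved in Sections \ref{Smax} and \ref{Smacro}.

\section{Background and results}\label{Sback}

\subsection{The setting}
Throughout, $d>6$. Let $\Omega=(-1,1)^d$ and $\Lambda_N=N\Omega\cap\Z^d$ (the box of \cite{W} is $\Lambda_{N+1}$). The cable graph $\Lambda_{N,c}$ consists of $\Lambda_N$ and of the open unit edges with an endpoint in $\Lambda_N$. We put $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$. We write $G$, $G_N$ and $G_D$ for the Green's functions of the whole cable graph, of $\Lambda_{N,c}$ and of a subdomain $D$, normalized so that $G=(-\Delta)^{-1}$ on $\Z^d$. The GFF $\phi$ in $D$ has covariance $G_D$, and its clusters are the components of $\{\phi\ne0\}$ that contain a vertex. The cluster of $x$ is $\cC(x)$. For a subset $A$ of the cable graph, $|A|$ is its number of vertices, and sums over $A$ are sums over these vertices.

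Let $g=G(0,0)$ and $\beta=\sqrt{2/(\pi g)}$. The constant $\gamma=\gamma(d)\in(0,\infty)$, defined in \eqref{gamma} below, is the capacity per vertex of a large cluster. We put $\sigma=\beta^2\gamma/2$, and associate to each cluster the measure
$$\cZ_\cC=\frac1{\sigma N^4}\sum_{y\in\cC}\delta_{y/N},\qquad\text{with total mass }Z_\cC=\frac{|\cC|}{\sigma N^4}.$$

In the continuum, let $\cG$ be the inverse of $-\Delta$ in $\Omega$ with zero boundary conditions. Let $\N_x$ be the excursion measure from $x$ of super-Brownian motion with generator $\Delta$ and branching mechanism $u^2$, killed on $\partial\Omega$. Under $\N_x$, $\cZ$ is the total occupation measure and $Z$ is its mass. Recall (see \cite{LG}) that for bounded $h\ge0$, the function $U_h(x)=\N_x[1-e^{-\cZ(h)}]$ is the unique bounded non-negative solution of $U=\cG(h-U^2)$. Recall also that the $\N_x$-measure of reaching distance $r$ from $x$ is at most $C/r^2$. Define
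$$\lambda=\sup\{\mu\ge0:\ V=\cG(\mu+V^2)\text{ has a bounded solution}\}.$$
We will see in Section \ref{Scont} that $0<\lambda<\infty$, and that $\int_\Omega\N_x(Z\in\cdot)\,dx$ has a continuous decreasing density $p$.

\subsection{The results}
Unless stated otherwise, the clusters are those of $\Lambda_{N,c}$.

\begin{thm}\label{Tmax}
Let $t_N$ be the solution of $2N^{d-6}p(t)=\gamma\sigma\lambda t$. Then $\lambda t_N\sim(d-6)\log N$. On each half-line $(s_0,\infty)$, the points $Z_\cC-t_N$ converge in law to a Poisson process with intensity $\lambda e^{-\lambda s}ds$. In particular,
$$P\big[\max_\cC|\cC|\le\sigma N^4(t_N+s)\big]\to\exp(-e^{-\lambda s}),\qquad\frac{\max_\cC|\cC|}{N^4\log N}\to\frac{(d-6)\sigma}{\lambda}\ \text{ in probability}.$$
When $7\le d\le15$, there is a constant $b_d$ such that
$$\lambda t_N=(d-6)\log N-\tfrac52\log\log N+b_d+o(1).$$
\end{thm}

Consider next pairs made of a finite measure on $\overline\Omega$ (with the weak topology) and a non-empty compact subset of $\overline\Omega$ (with the Hausdorff metric). Let $F$ be a bounded continuous function of such a pair, that vanishes when the mass and the diameter are both smaller than some $a>0$. Write $F(\cC)=F(\cZ_\cC,(\cC\cap\Z^d)/N)$ and $F(\cZ)=F(\cZ,\supp\cZ)$.

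\begin{thm}\label{Tsbm}
(i) If $x_N/N\to x\in\Omega$, then $N^2E[F(\cC(x_N))]\to(2/\gamma)\N_x[F(\cZ)]$.

(ii) In $L^1$,
$$N^{6-d}\sum_\cC F(\cC)\to\frac2{\gamma\sigma}\int_\Omega\N_x[F(\cZ)/Z]\,dx,$$
and this integral converges absolutely.
\end{thm}

\begin{corollary}\label{Cor}
(i) The non-increasing function $I(a)=\frac2{\gamma\sigma}\int_\Omega\N_x[1/Z;\diam\supp\cZ>a]\,dx$ is positive and finite on $(0,2)$. At each of its continuity points, the number of clusters with diameter greater than $aN$ is $(I(a)+o(1))N^{d-6}$ in probability. For every $a\in(0,2)$, this number is of order $N^{d-6}$.

(ii) Theorem \ref{Tsbm}(i) holds for the cluster of $0$ in the whole cable graph of $\Z^d$, with the excursion measure $\N_0$ in $\R^d$. In particular, for this cluster,
$$N^2P[0\leftrightarrow\partial\Lambda_N]\to\frac2\gamma\N_0[\supp\cZ\not\subset\Omega],\qquad P[|\cC(0)|>n]\sim\frac2{\pi\sqrt{\gamma gn}}.$$
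\end{corollary}

Under $\N_0$ in $\R^d$ and given its mass, $\cZ$ is a rescaled integrated super-Brownian excursion, so that (ii) confirms the prediction of \cite{W}.

\subsection{Tools and conventions}
The positive constants $c$ depend on $d$ only. The constants $c'$ and $C$ may also depend on parameters that stay fixed as $N\to\infty$. The letter $\Pi$ stands for quantities bounded by $C(\log N)^C$. An event is \emph{negligible} if its probability is $O(\exp(-N^c))$. We write $B(z,\ell)$ for the box with centre $z$ and radius $\ell$, and $B_c(z,\ell)$ for the union of the closed edges inside it. We use the following known facts.

(F1) \cite{Lupu} The GFF has the strong Markov property. Its clusters in $D$ are distributed as those of the loops of the loop-soup that stay in $D$. Hence one can couple the clusters so that they increase with the domain. Moreover, $P[x\leftrightarrow y]=\frac2\pi\arcsin\big(G_D(x,y)/\sqrt{G_D(x,x)G_D(y,y)}\big)$.

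(F2) \cite[Theorems 1.1 and 1.2, Lemma 5.3]{CD} In $\Z^d$, and therefore in all subdomains,
\begin{gather*}
P[0\leftrightarrow\partial B(0,\ell)]\le C\ell^{-2},\qquad P[|\cC(0)|\ge n]\le Cn^{-1/2},\\
P\big[\max_\cC|\cC\cap B(0,\ell)|>L\ell^4\big]\le C\ell^de^{-cL}.
\end{gather*}
The last bound is a form of the moment estimate of \cite{W}.

(F3) Eisenbaum's isomorphism \cite[Theorem 8.1.3]{MR}. Let $\phi$ be the GFF on the whole cable graph. Let $\mathsf L$ be the total local time of an independent cable Brownian motion started from $0$, with $E[\mathsf L_y]=G(0,y)$. Then for $s>0$ and functionals $F$ for which the two sides are integrable,
$$E[(\phi_0+s)F(|\phi+s|)]=sE\big[F\big(\sqrt{(\phi+s)^2+2\mathsf L}\big)\big].$$

(F4) The Lipschitz constants of $G_Nf$ and $\cG H$ are at most $CN\|f\|_\infty$ and $C\|H\|_\infty$ (use odd reflection in the faces and interior gradient estimates). For Lipschitz $H$,
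$$\|N^{-2}G_N[H(\cdot/N)]-(\cG H)(\cdot/N)\|_\infty\le CN^{-c}\|H\|_{\rm Lip},$$
where $\|H\|_{\rm Lip}$ includes the supremum norm (use interior Schauder estimates and the maximum principle in a slightly smaller cube).

A set $A\subset\Lambda_{N,c}$ is \emph{$L$-sparse} if $|A\cap B(z,\ell)|\le L\ell^4$ for all $z\in\Z^d$ and $\ell\ge1$. It is \emph{$L$-tame} if moreover $|\phi|\le L$ at its vertices. By (F2), all clusters are $L$-tame with probability at least $1-CN^Ce^{-cL}$. Since $d\ge7$, a dyadic decomposition shows that for $L$-sparse $A$, all $z$ and all $r\ge1$,
\begin{equation}\label{sparse}
\begin{aligned}
&\sum_{w\in A}G(z,w)\le CL,&&\sum_{w\in A,\,|w-z|>r}G(z,w)\le CL/r,\\
&\sum_{w\in A}(1+|z-w|)^{3-d}\le CL\log N,&&\sum_{w\in A}(1+|z-w|)^{4-d}\le CLN.
\end{aligned}
\end{equation}

\section{The total mass in the continuum}\label{Scont}

Let $V_\mu(x)=\N_x[e^{\mu Z}-1]$. Expanding the equation for $U_s$ at small $s$ shows that $V_\mu=\sum_{n\ge1}a_n\mu^n$ for $\mu\ge0$, where $a_1=\cG1$ and $a_n=\cG(\sum_{0<i<n}a_ia_{n-i})$. Thus $V_\mu=\cG(\mu+V_\mu^2)$, and $V_\mu$ lies below every non-negative supersolution of this equation. In particular it is bounded when $\mu<\lambda$. A contraction argument gives $\lambda>0$, and testing against the first Dirichlet eigenfunction gives $\lambda<\infty$. By analytic continuation, the equation also holds when $\Re\mu=\mu_0\in(0,\lambda)$, and then
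\begin{equation}\label{Vbounds}
\Re V_\mu\le V_{\mu_0},\qquad|V_\mu|\le C|\mu|.
\end{equation}

\begin{proposition}\label{Pcont}
The density $p$ exists, and $p(z)=\int e^{-sz}m(ds)$ for a positive measure $m$ with $\min\supp m=\lambda$. When $d\le15$, $p(z)\sim bz^{-3/2}e^{-\lambda z}$ as $z\to\infty$, for some $b>0$.
\end{proposition}

In particular, $e^{\lambda z}p(z)$ is non-increasing and log-convex, and
\begin{equation}\label{ratio}
\frac{p(z+s)}{p(z)}\to e^{-\lambda s},\quad\frac{\log p(z)}z\to-\lambda\quad(z\to\infty),\qquad p(z)\le p(y)e^{C|z-y|}\quad(y,z\ge1).
\end{equation}

\begin{proof}
\emph{Complete monotonicity.} The lattice equation $-\Delta v=\mu+v^2$ in $\Lambda_N$ reads $v(x)=\Psi(\mu+\sum_{y\sim x}v(y))$, where $\Psi(w)=d-\sqrt{d^2-w}$. The function $\Psi$ preserves the upper half-plane and has non-negative Taylor coefficients. Iterate this map starting from $v=0$. As a function of $\mu$, each iterate preserves the upper half-plane, vanishes at $0$, and is real and analytic on a half-line $(-\infty,\mu_1)$ with $\mu_1>0$. By Nevanlinna's representation, it equals $\int\mu(1-r\mu)^{-1}\rho(dr)$ for a positive measure $\rho$ on $[0,\infty)$. Its Taylor coefficients therefore form a Stieltjes moment sequence.

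These coefficients increase along the iteration to the lattice analogues $a_n^N$ of the $a_n$, and $N^{2-4n}a_n^N-a_n(\cdot/N)\to0$ uniformly by (F4). Stieltjes moment sequences are stable under sums and limits. So $\int_\Omega a_n=\int r^{n-1}\rho(dr)$ for some positive $\rho$, which is carried by $[0,1/\lambda]$.

Let $\nu=\int_\Omega\N_x(Z\in\cdot)\,dx$. The $j$-th moment of $z\nu(dz)$ is $(j+1)!\int r^j\rho(dr)$. This moment problem is determinate, so $z\nu(dz)$ is the mixture under $\rho$ of the Gamma laws with shape $2$ and scale $r$. It has no atom at $0$, hence $\rho(\{0\})=0$ and $p(z)=\int r^{-2}e^{-z/r}\rho(dr)$.

\emph{The edge of the support.} It remains to see that if $V=V_\mu$ is integrable, then $\mu\le\lambda$. We use the truncation of \cite{BCMR}. For $0<\mu'<\mu$, the function
$$\Theta(v)=\sqrt{\mu'}\tan\big(\sqrt{\mu'/\mu}\,\arctan(v/\sqrt\mu)\big)$$
is bounded on $[0,\infty)$ and satisfies $\Theta'=(\mu'+\Theta^2)/(\mu+v^2)$. It is concave because $\Theta(v)\le v$. With $h_n=(\mu+V^2)\wedge n$, concavity gives
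$$\Theta(V)\ge\Theta(\cG h_n)\ge\cG(\Theta'(\cG h_n)h_n)\ge\cG(\Theta'(V)h_n).$$
Letting $n\to\infty$, we see that $\Theta(V)$ is a bounded supersolution for $\mu'$. Hence $\mu'\le\lambda$.

\emph{The case $d\le15$.} This follows the classical argument of \cite{CR}. Let $\mu<\lambda$ and $V=V_\mu$. The positive function $\partial_\mu V$ solves $(-\Delta-2V)\partial_\mu V=1$, so $\int|\nabla\xi|^2\ge2\int V\xi^2$ on $H^1_0(\Omega)$. Take $\xi=V^j$, and test the equation for $V$ against $V^{2j-1}$. This gives
$$2\int V^{2j+1}\le\frac{j^2}{2j-1}\int(V^{2j+1}+\mu V^{2j-1}).$$
So $V$ is bounded in $L^q$, uniformly in $\mu$, for all $q<5+2\sqrt2$. As $d\le15$, we can choose such a $q$ and some $q'$ with $\max(d,q)/2<q'<q$. Then
$$\|V\|_\infty\le C+C\|V^2\|_{q'}\le C+C\|V\|_\infty^{2-q/q'},$$
and the last exponent is less than $1$. Hence $V_\lambda$ is bounded, and $V_\mu\to V_\lambda$ uniformly by (F4).

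The first eigenvalue of $-\Delta-2V_\lambda$ is $0$, since otherwise the implicit function theorem would give solutions for some $\mu>\lambda$. Let $\chi>0$ be the eigenfunction. The difference $W=V_\lambda-V_\mu$ solves $(-\Delta-2V_\lambda)W=\lambda-\mu-W^2$, so $(\lambda-\mu)\int\chi=\int W^2\chi$. In particular $\lambda-\mu=O(\|W\|_\infty^2)$, and compactness of $\cG$ gives $W/\|W\|_\infty\to\chi/\|\chi\|_\infty$. Therefore, as $\mu\uparrow\lambda$,
$$\int_0^\infty(1-e^{-(\lambda-\mu)z})e^{\lambda z}p(z)\,dz=\int W\sim\sqrt{\lambda-\mu}\;\Big(\int\chi\Big)^{3/2}\Big(\int\chi^3\Big)^{-1/2}.$$
Since $e^{\lambda z}p(z)$ is monotone, Karamata's theorem and the monotone density theorem conclude.
\end{proof}

\section{Exploring a cluster}\label{Sexp}

\subsection{The exponential martingale}
We fix small constants $\eta=\eta(d)$ and $\eps=\eps(d)$, with $\eps$ much smaller than $\eta$. To treat several clusters at once, we allow for a \emph{hole} $K$. This is an $N^\eps$-sparse union, possibly empty, of closures of clusters. The field $\phi$ is now the GFF in $D=\Lambda_{N,c}\setminus K$, extended by $0$. All estimates are uniform in $K$.

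The \emph{star} of a vertex is the union of its closed edges. Put $q_A(y)=\sum_{w\in A}G(y,w)$. If $A$ is covered by the stars of its vertices, Brownian motion from $y$ hits $A$ with probability at most $Cq_A(y)$.

Fix a vertex $x\in D$, and let $\cC=\cC(x)$. We first reveal $\phi_x$. At each later step, a fixed rule selects a vertex $v$ that has been reached and an edge $e=[v,v']$ that has not yet been followed from $v$. We reveal $\phi$ along $e$, up to its first zero or up to $v'$. This ends after at most $2d|\cC|+1$ steps.

Let $A_n$ be the closed set revealed after $n$ steps and $\cF_n$ the corresponding $\sigma$-field. The index $\infty$ refers to the end of the exploration. Given $\cF_n$, the field is the sum of $h_n=E[\phi|\cF_n]$ and of a GFF in $D\setminus A_n$. The function $h_n$ has the sign of $\phi_x$, and $h_\infty=\phi1_\cC$.

For complex functions $f,f'$ on $\Lambda_N$, put $u_f=G_Df$ (this function is linear along edges) and
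\begin{gather*}
X(f)=\sum_{y\in\cC}f(y),\qquad\Phi(f)=\sum_{y\in\cC}f(y)|\phi_y|,\qquad Q_n(f,f')=\langle f,(G_D-G_{D\setminus A_n})f'\rangle,\\
Q_n(f)=Q_n(f,f),\qquad M_n(f)=\exp\big(\langle f,h_n\rangle-\tfrac12Q_n(f)\big).
\end{gather*}
All brackets are bilinear. The Markov property shows that $M_n(f)$ is the conditional expectation of $\exp(\langle f,\phi\rangle-\frac12\langle f,G_Df\rangle)$ given $\cF_n$. For real $f$, it is therefore the density on $\cF_n$ of the law $P^f$ of $\phi+u_f$.

Let $E_+$ be the expectation given $\phi_x>0$. This conditioning does not change the law of $\cC$. For a stopping time $\tau\ge1$ and real $f$, we get $E_+[M_\tau(f)]=2P[\phi_x+u_f(x)>0]$. Both sides extend to entire functions of $f$. Hence, for complex $f$ with $|u_f(x)|\le1$ and $\dist(x,K)>2$,
\begin{equation}\label{key}
E_+[M_\tau(f)]=1+\beta_xu_f(x)+O(|u_f(x)|^3),\qquad\beta_x=\sqrt{2/(\pi G_D(x,x))}.
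\end{equation}

\begin{lemma}\label{Lbasic}
(a) For real $f$, $Q_n(f)$ is non-negative and non-decreasing in $n$. If $0\le f\le f'$, then $Q_n(f')-Q_n(f)$ is non-decreasing in $n$.

(b) Let $\rho^f$ be the hitting measure on $A_n$ of Brownian motion started from the measure $f$ and killed outside $D$. Then $G_D\rho^f=u_f$ on $A_n$, and $Q_n(f,f')=\int u_{f'}d\rho^f$. The total variation of $\rho^f$ on each star is at most $C\|G_N|f|\|_\infty$, so that $|Q_n(f)|\le C|A_n|\,\|G_N|f|\|_\infty^2$.

(c) If $f$ is real and $m$ is a positive measure on $A_n$ with $Gm\le1$ on $A_n$, then $Q_n(f)\ge\int u_f^2\,dm$.

(d) Let $K=\emptyset$, and define $f_{[s]}$ by $G_Nf_{[s]}=s$ on $\Lambda_N$. If $f$ is real, $|A_\tau|\le n$ and $\mathcal A\in\cF_\tau$, then $P^{f+f_{[s]}}[\mathcal A]\le e^{Cns^2}P^f[\mathcal A]^{1/2}$.

(e) Let $K=\emptyset$ and $L\le\Pi$. Let $\mathcal A$ be either $\{\phi_x>0,\ |\cC|>LN^4\}$ or $\{\phi_x>0,\ \cC\text{ is not $L$-tame}\}$. If $f,f'$ are real and $u_f\le u_{f'}+N^{-2-c}$, then $P^f[\mathcal A]\le2P^{f'}[\mathcal A]^{1/2}$ for large $N$.
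\end{lemma}

\begin{proof}
For (a), the kernel $G_{D\setminus A_n}-G_{D\setminus A_{n+1}}$ is non-negative, both pointwise and as a quadratic form. The identities in (b) are the strong Markov property of Brownian motion. A path from a vertex $z$ hits a star only if it hits one of its vertices $y$, which has probability at most $2dG_N(z,y)$. This gives the bounds in (b).

For (c), write $u=u_f$. Then $Q_n(f)=\langle\rho^f,G_D\rho^f\rangle\ge2\int u^2dm-\langle um,G_D(um)\rangle$. The last term is at most $\int u^2dm$, because $2|u(w)u(w')|\le u(w)^2+u(w')^2$.

For (d), use Cauchy--Schwarz, the identity $M_\tau(f+f_{[s]})^2/M_\tau(f)=M_\tau(f+2f_{[s]})e^{Q_\tau(f_{[s]})}$, and (b). Note that $f_{[s]}$ has constant sign.

In (e), the event increases with the field and is decided before $|A_n|$ exceeds $\Pi N^4$. So (d) applies with $s=N^{-2-c}$.
\end{proof}

\subsection{Sums of local functions}
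Let $R=\lfloor N^\eta\rfloor$. With the notation of (F3), put $\Gamma=\sqrt{\phi^2+2\mathsf L}$ and $\kappa(F)=E[F(\Gamma)/\Gamma_0]$. As $\Gamma_0^2/g$ is chi-square with three degrees of freedom, $\kappa(1)=\beta$ and $E[\Gamma_0^{-2}]<\infty$.

\begin{lemma}\label{Lconc}
Let $F$ be a measurable function of the restriction of $|\phi|$ to $B_c(0,R)$, with values in $[0,1]$, and let $F_y$ be its translate by $y$. There is a function $\omega$ on $B(0,R)$, with $|\omega|\le C$ and $\sum\omega=\kappa(F)$, such that the following holds. For each $\psi$ supported in $\Lambda_N$ with $|\psi|\le1$, outside a negligible event,
$$\Big|\sum_{y\in\cC}\psi(y)E[F_y|\cF_\infty]-\Phi(\omega*\psi)\Big|\le N^{5/4}|\cC|^{1/2}.$$
When $F=1$, $\omega=\beta\delta_0$. Also, $\Phi(q_K)\le N^{5/4}|\cC|^{1/2}$ outside a negligible event.
\end{lemma}

\begin{proof}
Put $S_y=\sgn(\phi_y)F_y$. Given its values at the vertices, the field consists of independent Brownian bridges on the edges. Averaging $S_0$ over these bridges gives an odd function $\bar S$ of the values on $B=B(0,R)$.

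Let $m(h,\Sigma)$ be the mean of $\bar S$ under the Gaussian law with mean $h$ and covariance $\Sigma$. On the convex set $\{\Sigma\ge I/(4d)\}$, the partial derivatives of $m$ in $h$ of order at most three are bounded by $C$, and derivatives in $\Sigma$ are multiples of second derivatives in $h$. Defining $\omega(z)=\partial_{h(z)}m(0,G|_B)$, we get
\begin{equation}\label{taylor}
|\partial_{h(z)}m(h,\Sigma)-\omega(z)|\le R^C(\|h\|_\infty+\|\Sigma-G|_B\|_\infty),
\end{equation}
where the norms are entrywise. The sum of $\omega$ is the derivative at $s=0$ of $E[\sgn(\phi_0+s)F(|\phi+s|)]$, for the field on the whole cable graph. It equals $\kappa(F)$, by (F3) applied to $F/|\phi_0+s|$. Indeed, on the box, the law of $\phi+s$ is continuous in $s$ for the total variation distance, and $\mathsf L_0^{-1/2}$ is integrable.

Consider the centred variable
$$S=\sum_y\psi(y)\Big(S_y-\sum_z\omega(z)\phi_{y+z}\Big).$$
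Changing the sign of the field off $\cC$ preserves its conditional law given $\cF_\infty$. So the quantity to be bounded is $|E[S|\cF_\infty]|$. We estimate the increments of the martingale $E[S|\cF_n]$, as long as $A_n$ is $N^\eps$-tame.

Let $e=[v,v']$ be the edge followed at step $n+1$. The increment is $E[Y|\cF_{n+1}]$, where $Y=E[S|\cF_n,\phi|_e]-E[S|\cF_n]$. Given $\cF_n$, the variable $\xi=\phi_{v'}-h_n(v')$ is a centred Gaussian with variance at most $g$ (it vanishes if $v'\notin D\setminus A_n$). Off $e$, the field is $h_n+\xi k+\phi'$. Here $\phi'$ is a GFF in $D'=D\setminus(A_n\cup e)$, independent of $\phi|_e$, and $k(y)\le CG(v,y)$ is the probability to hit $v'$ before leaving $D\setminus A_n$.

The terms of $S$ with $|y-v|\le R+5$ contribute at most $R^C(1+|\xi|)$ to $Y$. For any other $y$, let $m_y(t)$ be the conditional mean of $S_y-\sum_z\omega(z)\phi_{y+z}$ when $\xi=t$. We claim that
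\begin{equation}\label{deriv}
|m_y'(t)|\le R^CN^\eps(1+|t|)\,G(v,y)\,J(y),\qquad J(y)=q_{A_n\cup K}(y)+\frac1{\dist(y,\partial\Lambda_N)}.
\end{equation}

Suppose first that $B_c(y,R+2)\subset D'$. The covariance $\Sigma$ of $\phi'$ on $B(y,R)$ is then at least $I/(4d)$. It differs from $G$ by at most $R^CJ(y)$, because $G-G_{D'}$ is the mean of $G$ at the exit point from $D'$. On this box, we also have $k\le R^CG(v,y)\le R^CJ(y)$ and $|h_n|\le R^CN^\eps J(y)$. So \eqref{deriv} follows from \eqref{taylor}.

Otherwise $J(y)\ge R^{-C}$. Take a $1$-Lipschitz function $\chi$ equal to $1$ on $B_c(y,R)$ and to $0$ off $B_c(y,R+1)$. On the support of $\chi$, the function $k$ is harmonic in $D'$ and vanishes on $\partial D'$. Hence $\chi k$ is in the Cameron--Martin space of $\phi'$, with energy $\int k^2|\chi'|^2\le R^CG(v,y)^2$. The Cameron--Martin formula bounds the derivative of the mean of $S_y$ by $R^CG(v,y)$, and the linear term obeys the same bound. This proves \eqref{deriv}.

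Since $\sum_yG(v,y)G(y,w)\le C(1+|v-w|)^{4-d}$, \eqref{sparse} gives $\sum_yG(v,y)q_{A_n\cup K}(y)\le CN^{1+\eps}$. Summing over the layers parallel to each face gives $\sum_{y\in\Lambda_N}G(v,y)/\dist(y,\partial\Lambda_N)\le CN\log N$. Thus $|Y|\le\theta(1+\xi^2)$, with $\theta=R^CN^{1+3\eps}$. The first step is treated in the same way, with $e=\{x\}$ and $G(x,y)$ added to $J(y)$.

By Jensen's inequality, the increments divided by $\theta$ have a bounded conditional exponential moment. Bernstein's inequality and a union bound over $n\le CN^d$ show that, outside a negligible event, the stopped martingale is bounded by $\theta N^\eps\sqrt n$ for all $n$. The event that $\cC$ is not $N^\eps$-tame is negligible, and $n\le2d|\cC|+1$. The first claim follows if $\eta$ and $\eps$ are small enough.

For the last claim, repeat the argument with $S=\langle q_K,\phi\rangle$, for which $|Y|\le CN^{1+\eps}|\xi|$.
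\end{proof}

\subsection{Capacity and volume}
Let $e_A$ be the equilibrium measure of the closure of a bounded connected set $A$, in the whole cable graph. Thus $Ge_A=1$ on $A$. For a vertex $y\in A$, let $e_A(y)$ be the mass of the points at which $A$ ends along the edges issued from $y$.

Consider such an endpoint on an edge $[y,z]$, at distance $t$ from $z$. Its mass is $t^{-1}$ times the probability that Brownian motion from $z$ avoids $A$. To avoid $A$, the motion must first reach another neighbour of $z$, which has probability at most $2dt$. It follows that $e_A(y)\le4d^2$. For the same reason, if $A\subset A'$ and $A'\setminus A$ is covered by stars of vertices of $A'$ at distance greater than $r\ge4$ from $y$, then
\begin{equation}\label{ediff}
0\le e_A(y)-e_{A'}(y)\le C\sum_{w\in A',\,|w-y|>r}G(y,w).
\end{equation}

Let $F^R$ be $e_A(0)$, where $A$ is the \emph{local cluster} of $0$, that is, its component in $\{\phi\ne0\}\cap B_c(0,R)$. This quantity decreases with $R$, and we define
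\begin{equation}\label{gamma}
\gamma=\beta^{-1}\lim_{R\to\infty}\kappa(F^R).
\end{equation}
Our errors will be measured by $\cE=N^{-4}\big(N^{-c}|\cC|+N^{3/2}|\cC|^{1/2}\big)$. By (F1) and (F2), $E|\cC|\le CN^2$ and $E|\cC|^{1/2}\le C\log N$, so that
\begin{equation}\label{Emean}
E[\cE]\le CN^{-2-c}.
\end{equation}

\begin{proposition}\label{Plln}
One has $\gamma>0$. Let $|\psi|\le1$, $|f|\le N^{-4}$ and $u=G_Nf$. Outside a negligible event,
$$N^{-4}|\beta\Phi(\psi)-X(\psi)|+\Big|\int u^2de_\cC-\gamma X(u^2)\Big|+|Q_\infty(f)-\gamma X(u^2)|\le C\cE.$$
\end{proposition}

\begin{proof}
The first term is bounded by Lemma \ref{Lconc} with $F=1$. We may assume that $\cC$ is $N^\eps$-tame.

\emph{Localization.} Put $r=R^{1/(2d)}$. Let $b$ be the indicator that some vertex of $B(0,r)$ has a component in $\{\phi\ne0\}\cap B_c(0,R)$ that reaches the boundary of this box and does not contain $0$. We first show that
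\begin{equation}\label{rates}
\kappa(b)+|\kappa(F^R)-\beta\gamma|\le CR^{-c}.
\end{equation}

With probability $1-O(R^{-1/2})$, the Brownian path does not return to $B(0,2\sqrt R)$ after leaving $B(0,R-1)$. In that case, the part of $\{\mathsf L>0\}$ in $B_c(0,\sqrt R)$ lies in the local cluster of $0$ for $\Gamma$. If moreover $b(\Gamma)=1$, then a cluster of $\phi$ joins $B(0,r)$ to distance $\sqrt R$. By (F2), this has probability at most $Cr^d/R$. Cauchy--Schwarz now bounds $\kappa(b)$.

The component $\mathcal I$ of $0$ in $\{\Gamma>0\}$ is the union of $\{\mathsf L>0\}$ and of the components of $\{\phi\ne0\}$ that meet it. So $P[w\in\mathcal I]\le C\sum_zG(0,z)G(z,w)\le C|w|^{4-d}$. By \eqref{ediff}, for all $R'>R$,
$$0\le F^R(\Gamma)-F^{R'}(\Gamma)\le Cb(\Gamma)+C\min\Big(1,\sum_{w\in\mathcal I,\,|w|>r}G(0,w)\Big).$$
The last sum has mean at most $Cr^{6-d}$, and Cauchy--Schwarz gives \eqref{rates}.

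\emph{The equilibrium measure.} For $y\in\cC$, let $b'_y$ indicate that some vertex of $\cC\cap B(y,r)$ is not in the local cluster of $y$. Then $b'_y\le b_y$. As $b'_y$ is $\cF_\infty$-measurable, $b'_y\le E[b_y|\cF_\infty]$. By \eqref{ediff} and \eqref{sparse},
$$0\le F^R_y-e_\cC(y)\le CE[b_y|\cF_\infty]+CN^\eps/r.$$
By (F4), $\psi_1=N^4u^2$ is bounded and $C/N$-Lipschitz on $\Z^d$. Hence $\omega*\psi_1=\kappa(F)\psi_1+O(R^C/N)$ in Lemma \ref{Lconc}, and likewise for $|\psi_1|$. Apply that lemma to $(F^R,\psi_1)$ and to $(b,|\psi_1|)$, and use \eqref{rates}. This gives
$$\sum_{y\in\cC}u(y)^2e_\cC(y)=\beta\gamma\Phi(u^2)+O(\cE)=\gamma X(u^2)+O(\cE).$$
The left-hand side differs from $\int u^2de_\cC$ by $O(N^{-5}|\cC|)$.

\emph{The quadratic form.} Suppose first that $K=\emptyset$, and let $m=u\,e_\cC$. If $z\in\overline\cC$, then $\int G(z,w)e_\cC(dw)=1$. If $z\in\partial\Lambda_N$, then $u(z)=0$. In both cases, by (F4) and \eqref{sparse},
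$$|Gm(z)-u(z)|=\Big|\int G(z,w)(u(w)-u(z))e_\cC(dw)\Big|\le CN^{-3+2\eps}.$$
By the maximum principle, $|G_Nm-u|\le CN^{-3+2\eps}$ on $\overline\cC$. Now $\int G_Nm\,d\rho^f=\int u\,dm$, and $\rho^f$ has total variation at most $CN^{-2}|\cC|$. Hence
$$Q_\infty(f)=\int u\,d\rho^f=\int u^2de_\cC+O(N^{-5+2\eps}|\cC|).$$
This computation is deterministic, and applies to the set $\overline\cC$ when there is a hole as well.

Adding the hole changes $u_f$ by at most $CN^{-2}q_K(y)$ on the star of $y$. It changes $\rho^f$ only through paths that hit $K$ and then $\overline\cC$, whose total weight is at most $CN^{-2}X(q_K)$. So it changes $Q_\infty(f)$ by at most $CN^{-4}X(q_K)$. Since $q_K\le CN^\eps$, Lemma \ref{Lconc} gives $X(q_K)\le CN^{4/3}|\cC|^{1/2}$, which suffices.

\emph{Positivity.} Take $K=\emptyset$, $x=0$ and $f=N^{-4}$. If $\cC$ is $\log^2N$-sparse, Lemma \ref{Lbasic}(c) and \eqref{sparse} give $Q_\infty(f)\ge cX(u^2)/\log^2N$. Also $E[X(u^2)]\ge cN^{-2}$ by (F1). Taking expectations and using \eqref{Emean}, we get $\gamma\ge c/\log^2N-CN^{-c}$, which is positive for large $N$.
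\end{proof}

\section{Laplace transforms}\label{Slap}

We write $\cZ$ and $Z$ for $\cZ_{\cC(x)}$ and its mass, and put $T=\log^2N$ and $\alpha=2/(\beta\gamma)$. Let $\|H\|_{\rm Lip}\le\Pi$, $V=\cG H$ and $f=\alpha N^{-4}H(\cdot/N)$. By (F4) and Proposition \ref{Plln}, $G_Nf=\alpha N^{-2}(V(\cdot/N)+O(N^{-c}))$ and, on $\{\phi_x>0\}$ and outside a negligible event,
\begin{equation}\label{logM}
\log M_\infty(f)=\cZ(H-V^2)+O(\Pi\cE).
\end{equation}
Note that $\Pi\cE\le CN^{-c}(1+Z)$. We write $f_\mu$ for the function $f$ that corresponds to $H=\mu+V_\mu^2$, in which case $\cZ(H-V^2)=\mu Z$.

Since $E_+[M_\infty(f_\mu)]\le2$ for $0<\mu<\lambda$, \eqref{logM} and Markov's inequality show that for every $\mu<\lambda$ and $z\ge0$,
\begin{equation}\label{tail}
P[Z>z]\le Ce^{-\mu z}+C\exp(-N^c).
\end{equation}

\begin{proposition}\label{Plap}
Fix $\mu_0\in(0,\lambda)$. The following hold uniformly in $x\in\Lambda_N$, with an exponent $c$ that does not depend on $\mu_0$.

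(i) If $K=\emptyset$, $h\ge0$ and $\|h\|_{\rm Lip}\le\Pi$, then $\frac\gamma2N^2E[1-e^{-\cZ(h)}]=U_h(x/N)+O(N^{-c})$.

(ii) If $K=\emptyset$, $\Re\mu=\mu_0$ and $|\Im\mu|\le\log N$, then $\frac\gamma2N^2E[e^{\mu Z}-1;Z\le T]=V_\mu(x/N)+O(N^{-c})$.

(iii) For any hole, $\frac\gamma2N^2E[e^{\mu_0Z}-1;Z\le T]\ge V_{\mu_0}(x/N)-Cq_K(x)-CN^{-c}$.
\end{proposition}

\begin{proof}
In (i) we take $H=U_h^2-h$, so that $V=-U_h$ and $H-V^2=-h$. In (ii) and (iii) we take $f=f_\mu$, with $\mu=\mu_0$ in (iii). Statement (iii) is trivial if $\dist(x,K)\le2$ (with $Z=0$ for $x\in K$), so we exclude this case.

Stop the exploration at the time $\tau$ when it ends or when $|A_n|$ first exceeds $\sigma TN^4$. By Lemma \ref{Lbasic}(b),
$$|M_\tau(f)|^2=M_\tau(2\Re f)\exp\big(Q_\tau(\Re f)+Q_\tau(\Im f)\big)$$
has mean at most $e^\Pi$. Negligible events can therefore be discarded from expectations of $M_\tau(f)$. The same holds if $T$ is replaced by another power of $\log N$.

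On $\{Z\le T\}$, \eqref{logM} gives $M_\tau(f)=e^{\cZ(H-V^2)}(1+O(\Pi\cE))$. In case (i), the error has mean $O(N^{-2-c})$ by \eqref{Emean}. In the other cases, put $\Theta=E[e^{\mu_0Z}-1;Z\le T]$. Separating $Z\le1$ from $Z>1$, we see that the mean error is $O(N^{-2-c}+N^{-c}\Theta)$. For $\mu=\mu_0$ the martingale is positive, and \eqref{key} and \eqref{tail} then give $\Theta\le CN^{-2}$. So the mean error is $O(N^{-2-c})$ in all cases.

When $K=\emptyset$, we have $|\beta_x-\beta|\le C/\dist(x,\partial\Lambda_N)$ and $|u_f(x)|\le\Pi N^{-3}\dist(x,\partial\Lambda_N)$. So $\beta_xu_f(x)=\frac2\gamma N^{-2}(V(x/N)+O(N^{-c}))$. In case (iii), $\beta_x\ge\beta$ and $u_f(x)\ge\max(0,G_Nf(x)-CN^{-2}q_K(x))$. In view of \eqref{key}, all three statements now follow from
\begin{equation}\label{UI}
E_+[|M_\tau(f)|;Z>T]=O(N^{-\infty}),
\end{equation}
where $O(N^{-\infty})$ means smaller than every power of $N$.

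\emph{Case (i).} The left-hand side of \eqref{UI} is $2P^f[\phi_x>0,Z>T]$, and $u_f\le N^{-2-c}$. Use Lemma \ref{Lbasic}(e) with $f'=0$, and \eqref{tail}.

\emph{Real $\mu$.} We show that for $f=f_{\mu_0}$, for every hole and for $T\le T'\le\Pi$,
\begin{equation}\label{realtilt}
P^f[\phi_x>0,\ Z>T']\le Ce^{-c'T'}.
\end{equation}
We work on $\{\phi_x>0\}$. Take $\mu_1\in(\mu_0,\lambda)$ and $f'=f_{\mu_1}\ge f$. Let $W_n=N^{-4}\langle1,h_n\rangle$, so that $M_n(f)\le e^{CW_n}$. Outside a negligible event, $\beta W_\infty=\sigma Z+O(\cE)$, and so by \eqref{logM},
$$Y:=\log M_\infty(f')-\log M_\infty(f)\ge c'W_\infty-1.$$
The variable $\zeta=(c'W_\infty-1-Y)_+$ has second moment at most $N^C$, hence mean $O(\exp(-N^c))$.

Let $T''=\sigma T'/(2\beta)$, and let $\tau'$ be the first time at which $W_n\ge T''$. If there is no such time, then $M_\infty(f)\le e^{CT'}$, and $Z\le T'$ outside a negligible event. So this case contributes $O(\exp(-N^c))$ to \eqref{realtilt}. If $\tau'$ exists, then by Lemma \ref{Lbasic}(a),
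$$\log M_{\tau'}(f')-\log M_{\tau'}(f)\ge E[Y|\cF_{\tau'}]\ge c'T''-1-E[\zeta|\cF_{\tau'}].$$
We distinguish three possibilities.

- If $E[\zeta|\cF_{\tau'}]\le1$, then $M_{\tau'}(f)\le e^{2-c'T''}M_{\tau'}(f')$. This has $P^f$-probability at most $e^{2-c'T''}$.

- If $E[\zeta|\cF_{\tau'}]>1$ and $W_{\tau'}\le T''+1$, we are on a negligible event where $M_{\tau'}(f)\le e^{CT'}$.

- If $W_{\tau'}>T''+1$, then $|\phi|\ge N$ at some vertex, because the increments of $W_n$ are at most $CN^{-2}\max_{\Lambda_N}|\phi|$. This has $P^f$-probability $O(e^{-N})$.

This proves \eqref{realtilt}, and hence \eqref{UI} for real $\mu$.

\emph{Complex $\mu$.} We have $|M_\tau(f)|=M_\tau(\Re f)e^{Q_\tau(\Im f)/2}$. The event $\{Z>T\}$ is in $\cF_\tau$, so we may replace $M_\tau(\Re f)$ by $M_\infty(\Re f)$ in \eqref{UI}. By \eqref{Vbounds} and Lemma \ref{Lbasic}, $Q_\tau(\Im f)\le\min(Q_\infty(\Im f),C\log^6N)$. With $T'=\log^7N$, the left-hand side of \eqref{UI} is thus at most
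$$E_+[|M_\infty(f)|;T<Z\le T']+2e^{C\log^6N}P^{\Re f}[\phi_x>0,\ Z>T'].$$
The first term is $O(N^{-\infty})$, by \eqref{logM} and by \eqref{tail} with an exponent greater than $\mu_0$. By \eqref{Vbounds}, $u_{\Re f}\le u_{f_{\mu_0}}+N^{-2-c}$. So the second term is $O(N^{-\infty})$, by Lemma \ref{Lbasic}(e) and \eqref{realtilt}.
\end{proof}

It follows that a hole has little effect on the other clusters. Using (F1), couple the cluster of $x$ in $\Lambda_{N,c}$ with a smaller cluster of $x$ in $\Lambda_{N,c}\setminus K$. Let $Z_x\ge Z'_x$ be their masses. We have $\sum_xq_K(x)\le CN^{6+\eps}$. Subtracting (iii) from (ii) and using \eqref{tail}, we obtain
\begin{equation}\label{holes}
\sum_{x\in\Lambda_N}E\big[e^{\mu_0(Z_x\wedge T)}-e^{\mu_0(Z'_x\wedge T)}\big]\le CN^{d-2-c}.
\end{equation}

\section{The largest clusters}\label{Smax}

\begin{proof}[Proof of Theorem \ref{Tmax}]
The asymptotics of $t=t_N$ follow from Proposition \ref{Pcont} and \eqref{ratio}. Let $c$ be an exponent that works in both Proposition \ref{Plap} and \eqref{holes}. As it does not depend on $\mu_0$, we can fix $\mu_0$ so close to $\lambda$ that
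\begin{equation}\label{choice}
N^{-c}e^{-\mu_0t}=o(p(t)).
\end{equation}

\emph{First moment.} Let $\nu_N=\frac\gamma2N^{2-d}\sum_xP[Z_x\in\cdot\,,Z_x\le T]$ and $\nu=p(z)dz$. Summing Proposition \ref{Plap}(ii) over $x$ shows that $\int(e^{\mu z}-1)\,d(\nu_N-\nu)=O(N^{-c})$ when $\mu=\mu_0+i\theta$ and $|\theta|\le\log N$. The same statement at a real point of $(\mu_0,\lambda)$ bounds $\int ze^{\mu_0z}d\nu_N$. So this integral is $O(|\mu|)$ for all $\theta$.

The function $\psi_y(z)=e^{-(z-y)^2/2}$ satisfies
$$\psi_y(z)-\psi_y(0)=\frac1{\sqrt{2\pi}}\int_\R(e^{\mu z}-1)e^{-\mu y+\mu^2/2}\,d\theta.$$
We integrate this against $\nu_N-\nu$. The part $z\le1$, and the term $\psi_y(0)$ on $z>1$, contribute $O(e^{-y^2/3})$. Hence, uniformly in $y\ge t/2$,
\begin{equation}\label{gauss}
\int_{z>1}\psi_y\,d\nu_N=\int_1^\infty\psi_y(z)p(z)\,dz+O(N^{-c}e^{-\mu_0y}).
\end{equation}
Take $y=t+s_0$ and divide by $p(t)$. By \eqref{ratio} and \eqref{choice}, the result converges to $\int e^{-(s-s_0)^2/2}e^{-\lambda s}ds$, for every real $s_0$. This is the convergence of the two-sided Laplace transforms of the measures $e^{-s^2/2}1_{t+s>1}\nu_N(t+ds)/p(t)$. Therefore $\nu_N(t+ds)/p(t)$ converges vaguely to $e^{-\lambda s}ds$.

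Moreover, \eqref{gauss} and \eqref{ratio} give $\nu_N([t+s,t+s+1])\le Cp(t)e^{-\mu_0s}$ for all $s\ge0$. So $\nu_N((t+s,\infty))\sim p(t)e^{-\lambda s}/\lambda$ for each fixed $s$. Counting each cluster through its vertices, we get
\begin{equation}\label{mean}
E[\#\{\cC:Z_\cC>t+s\}]=\frac{2N^{d-6}}{\gamma\sigma}\int_{z>t+s}\frac{\nu_N(dz)}z+o(1)\to e^{-\lambda s}.
\end{equation}

\emph{Higher moments.} By \eqref{holes}, \eqref{tail} and \eqref{choice}, for fixed $s$ and $\delta>0$,
$$\sum_xP[Z_x>t+s,\ Z_x-Z'_x>\delta]=o(N^{d-2}p(t)).$$
Since $Z'_x\le Z_x$, the analogue of $\nu_N$ in $\Lambda_{N,c}\setminus K$ has the same tail asymptotics as $\nu_N$. So \eqref{mean} holds in that domain too, uniformly in the hole.

Let us now count only the $\log^3N$-tame clusters. In any of these domains, the expected number of the other clusters is $O(N^{-\infty})$. Given $j-1$ distinct tame clusters, their closures form a hole, and the remaining clusters are those of a GFF in its complement. By induction on $j$, for all intervals $I_1,\dots,I_j$ that are bounded from below,
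$$E\Big[\sum_{\cC_1,\dots,\cC_j\text{ distinct and tame}}\ \prod_{i\le j}1_{Z_{\cC_i}-t\in I_i}\Big]\to\prod_{i\le j}\int_{I_i}\lambda e^{-\lambda s}ds.$$
These are the factorial moments of the Poisson process, and the theorem follows.
\end{proof}

\section{The macroscopic clusters}\label{Smacro}

Proposition \ref{Plap}(i) identifies the limit of the measures $\cZ_\cC$. To pass to the sets and to count them, we must rule out long pieces that carry little mass. In the next two subsections, $K=\emptyset$, $L=\log^3N$, and tame means $L$-tame.

\subsection{Hitting probabilities}
Let $\cB$ be a closed Euclidean ball and $\cB^\delta$ its $\delta$-neighbourhood. We say that $\cC$ \emph{hits} $\cB$ if it has a vertex in $N\cB$. Put $\pi_s(y)=\N_y[e^{-sZ};\cZ(\cB^{2\delta})>0]$.

\begin{proposition}\label{Phit}
Fix $\cB$, $\delta>0$ and $j\ge1$, and put $\theta=\log^{-3j}N$. Uniformly in $0\le s\le\log^jN$ and in $x$ with $x/N\notin\cB^{3\delta}$,
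$$\tfrac\gamma2N^2E[e^{-sZ};\cC(x)\text{ hits }\cB]\le(1-\theta)^{-1}\pi_s(x/N)+C\theta s+CN^{-c}.$$
Moreover, $\pi_s\le C\exp(-c's^{1/4})$ off $\cB^{3\delta}$, for all $s\ge0$.
\end{proposition}

\begin{proof}
Let $\zeta$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $\cB^\delta$ and to $0$ off $\cB^{2\delta}$. Let $\chi$ be a smooth cut-off, equal to $1$ on $\cB^{\delta/4}$ and to $0$ off $\cB^{\delta/2}$. For a power $J$ of $\log N$ to be chosen, define
$$w(y)=\frac{J\chi(y/N)}{(1+\dist(y,N\cB))^2}\quad\text{on }\Lambda_N,$$
and $w=0$ at the other vertices. The distance to $N\cB$ is convex and $1$-Lipschitz. Taylor's formula therefore gives $\Delta w\le Cw^2/J+CJN^{-4}\zeta(\cdot/N)$ on $\Lambda_N$.

Put $h=s+J'\zeta$, with $J'\le\Pi$ to be chosen, and
$$f_1=(1-\theta)^{-1}\alpha N^{-4}(h-U_h^2)(\cdot/N),\qquad f_2=-\Delta w,\qquad f=-f_1-f_2.$$
Then $u_f=-u_1-w$, where $u_1=G_Nf_1\ge-N^{-2-c}$.

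Suppose that $\phi_x>0$ and that $\cC$ is tame. By \eqref{sparse}, Lemma \ref{Lbasic}(c) applies to $m=(1-\theta)e_\cC+\theta'\sum_{y\in\cC}\delta_y$, with $\theta'=c\theta/L$. Since $(u_1+w)^2\ge u_1^2+w^2/2-2N^{-4-2c}$, it gives
$$Q_\infty(f)\ge(1-\theta)\int u_1^2de_\cC+\tfrac12\theta'X(w^2)-C\cE.$$
On the other hand, $\Phi(f_2)\ge-CLX(w^2)/J-CLJ\cZ(\zeta)$. Choose $J$ so that $CL/J\le\theta'/8$ and $\theta'J^2/8\ge\log^2N$, and then $J'=CLJ$. As $w=J$ on $N\cB\cap\Lambda_N$,
$$-\log M_\infty(f)\ge\Phi(f_1)+\frac{1-\theta}2\int u_1^2de_\cC-J'\cZ(\zeta)+1_{\cC\text{ hits }\cB}\log^2N-C\cE.$$
In particular $M_\infty(f)\le e^\Pi$, so negligible events can be discarded. By Proposition \ref{Plln}, the first two terms on the right add up to $(1-\theta)^{-1}\cZ(h)+O(\Pi\cE)$. Hence
$$M_\infty(f)\le\big(e^{-sZ}1_{\cC\text{ does not hit }\cB}+e^{-\log^2N}\big)(1+\Pi\cE).$$
Clusters that are not tame contribute $O(N^{-\infty})$ to $E_+[M_\infty(f)]$, by Lemma \ref{Lbasic}(e) with $f'=0$. Since $w(x)=0$, \eqref{key} and \eqref{Emean} give
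$$\tfrac\gamma2N^2E[1-e^{-sZ}1_{\cC\text{ does not hit }\cB}]\le(1-\theta)^{-1}U_h(x/N)+CN^{-c}.$$
We subtract Proposition \ref{Plap}(i) for the constant function $s$, and use $U_h-U_s\le\pi_s$ and $U_s\le Cs$. This proves the first claim.

For the second one, $\pi_s$ is the limit as $J'\to\infty$ of $W=U_{s+J'1_{\cB^{2\delta}}}-U_s$. Off $\cB^{5\delta/2}$, we have $0\le W\le C$ and $\Delta W\ge2U_sW$. By the Feynman--Kac formula, $W(y)$ is at most $C$ times the probability that Brownian motion from $y$, killed at rate $2U_s$ and on $\partial\Omega$, travels a distance $\delta/2$. By scaling and monotonicity in the domain, $U_s\ge c\sqrt s$ at distance at least $s^{-1/4}$ from $\partial\Omega$. So during each displacement of length $10s^{-1/4}$, the motion is killed with probability at least $c$.
\end{proof}

\subsection{Thin clusters}

\begin{lemma}\label{Lthin}
For each $a>0$, $P[\diam\cC(x)\ge aN,\ Z\le\log^{-21}N]=O(N^{-\infty})$, uniformly in $x$.
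\end{lemma}

\begin{proof}
Let $\ell_0=N/\log^2N$ and $s=C_1L^2\ell_0^{-2}$, for a large constant $C_1$. Then $s^2N^4\log^{-21}N\to0$. By Lemma \ref{Lbasic}(d) and symmetry, it is enough to bound the $P^{-f_{[s]}}$-probability of the event $\mathcal A$ that $\phi_x>0$ and that $\cC$ has a vertex $y$ with $y_1-x_1\ge aN/(2d)$.

Let $u(y)=\exp((y_1-x_1)/\ell_0)$ on $\Lambda_N$ and $u=0$ at the other vertices. Then $f=-\Delta u\ge-2\ell_0^{-2}u$. We differentiate the identity $E[M_\infty(tf-f_{[s]});\phi_x>0]=P[\phi_x-s+t>0]$ at $t=0$. With $\rho=\rho^{f_{[s]}}\ge0$, this gives
\begin{equation}\label{linear}
E^{-f_{[s]}}\Big[\Phi(f)+\int u\,d\rho;\ \phi_x>0\Big]\le C.
\end{equation}

Suppose that $\cC$ is tame. Then $\Phi(f)\ge-2L\ell_0^{-2}X(u)$. We have $G_N\rho=s$ at each vertex $z\in\cC$, and $\rho$ gives mass at most $Cs$ to each star. So by \eqref{sparse}, $\int_{|w-z|\le CL}G(z,w)\rho(dw)\ge s/2$. Multiply by $u(z)$ and sum over $z\in\cC$. The measure $\rho$ does not charge the open edges that leave $\Lambda_N$, so $u(z)\le2u(w)$ in this integral. Using \eqref{sparse} again, we get $sX(u)\le CL\int u\,d\rho$. If $C_1$ is large, the integrand in \eqref{linear} is therefore at least $\ell_0^{-2}X(u)$.

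The shift is negative, so the event that $\phi_x>0$ and $\cC$ is not tame has $P^{-f_{[s]}}$-probability at most $\exp(-c\log^3N)$. Since $u\le\exp(2\log^2N)$, this event contributes at least $-1$ to \eqref{linear}. Thus $E^{-f_{[s]}}[X(u);\phi_x>0,\ \cC\text{ tame}]\le CN^2$. On $\mathcal A$ we have $X(u)\ge\exp(c'\log^2N)$, and Markov's inequality concludes.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{Tsbm}]
(i) Apply Proposition \ref{Plap}(i) to $1+h$ and to $h$, and subtract. The Laplace functionals of the finite measures $\frac\gamma2N^2(1-e^{-Z})P[\cZ\in\cdot\,]$ then converge, so these measures converge weakly to $(1-e^{-Z})\N_x[\cZ\in\cdot\,]$.

Let $\cB$ be a closed ball that does not contain $x$. For a given centre and all but countably many radii, the event that $\supp\cZ$ meets $\cB$ but not its interior $\cB^\circ$ is $\N_x$-null. We only use such balls. The function $\pi_0$ solves $\Delta\pi_0=\pi_0^2$ near $x$ when $\delta$ is small, so it is continuous there. Proposition \ref{Phit} with $s=0$ and $\delta\downarrow0$ gives
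$$\limsup\tfrac\gamma2N^2P[\cC\text{ hits }\cB]\le\N_x[\cZ(\cB^\circ)>0].$$
Weak convergence gives $\liminf\frac\gamma2N^2P[\cZ(\cB^\circ)>z]\ge\N_x[\cZ(\cB^\circ)>z]$ for $z>0$. Subtracting,
\begin{equation}\label{nohair}
\lim_{z\downarrow0}\limsup_{N\to\infty}N^2P[\cC\text{ hits }\cB,\ \cZ(\cB)\le z]=0.
\end{equation}

The complement in $\overline\Omega$ of any neighbourhood of $x$ is covered by the interiors of finitely many such balls, which can be taken arbitrarily small. So by \eqref{nohair}, the contribution of $\{Z\le z\}$ to $N^2E[F(\cC)]$ vanishes as $N\to\infty$ and then $z\to0$. On $\{Z>z\}$, consider a subsequential limit of the laws of the pair. The limiting compact set is connected and contains $\supp\cZ$. By \eqref{nohair}, it is contained in $\supp\cZ\cup\{x\}$. It is therefore equal to $\supp\cZ$.

(ii) We have $N^{6-d}E[\sum_\cC F(\cC)]=\sigma^{-1}N^{2-d}\sum_xE[F(\cC(x))/Z]$. Let $S=\log^{21}N$. For $1/S\le Z\le z$, one has $1/Z\le C\int_{1/(2z)}^Se^{-sZ}ds$. Cover $\overline\Omega$ by finitely many balls of radius much smaller than $a$. Lemma \ref{Lthin} and Proposition \ref{Phit} with $j=21$ then give, uniformly in $x$,
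$$N^2E[1/Z;\ \diam\cC(x)\ge aN,\ Z\le z]\le C\int_{1/(2z)}^\infty e^{-c's^{1/4}}ds+o(1).$$
The bound on $\pi_s$ gives the same estimate under $\N_x$. Also $N^2P[Z>z]\le C/z$. By (i) and dominated convergence, the integral in (ii) converges absolutely, and it is the limit of the expectations.

Suppose next that $F$ is a bounded Lipschitz function of the measure only, and that it vanishes for small masses. In the coupling used for \eqref{holes}, $F/Z$ changes by at most $C\min(1,Z_x-Z'_x)$. So a hole changes the mean of $\sum_\cC F(\cC)$ by $O(N^{d-6-c})$. Conditioning on one tame cluster, as in Section \ref{Smax}, we find that the variance of this sum is $o(N^{2(d-6)})$. This proves (ii) for such functions.

A general $F(\cZ)$ can be approximated by such functions $F'$ in $L^1(\int_\Omega Z^{-1}\N_x\,dx)$. The convergence of expectations, applied to $|F-F'|$, completes the proof.
\end{proof}

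\begin{proof}[Proof of Corollary \ref{Cor}]
For (i), approximate the indicator function from above and from below in Theorem \ref{Tsbm}(ii). The positivity of $I$ follows from the positivity of $\N_x[\cZ(\cB)\cZ(\cB')]$ for all balls $\cB,\cB'\subset\Omega$.

For (ii), by (F1) and (F2), the clusters of $0$ in $\Z^d$ and in $\Lambda_{mN,c}$ coincide outside an event of probability $C/(mN)^2$. Likewise, the excursions in $\R^d$ and in $m\Omega$ coincide outside a set of measure $C/m^2$. Apply Theorem \ref{Tsbm}(i) in $\Lambda_{mN,c}$ and let $m\to\infty$. By scaling, the mass and the radius have no atoms under $\N_0$. Finally $\N_0[1-e^{-sZ}]=\sqrt s$ in $\R^d$, so that $\N_0[Z>z]=(\pi z)^{-1/2}$. As $\sigma=\gamma/(\pi g)$, this gives the tail of the volume.
\end{proof}

\section{Some final comments}

The restriction $d\le15$ concerns only the expansion of the deterministic sequence $t_N$. The Poisson limit holds for all $d>6$. For $d\ge16$, the singular solution $2(d-4)/|y|^2$ of $-\Delta V=V^2$ is stable. This suggests that $V_\lambda$ can be unbounded and that the coefficient $5/2$ can change, but we have not determined the second term of $t_N$ in these dimensions.

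We expect the function $I$ of Corollary \ref{Cor} to be continuous on $(0,2)$, but we have not proved it. Theorem \ref{Tsbm} describes the clusters as measures and as subsets of $\R^d$, and says nothing about their intrinsic metric. Finally, the polynomial error bounds of Section \ref{Sexp} require $d>6$, and the case $d=6$ is not covered.

\end{document}
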